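\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\e}{\varepsilon}
\newcommand{\Ks}{\mathcal K^*_D}
\newcommand{\se}{\sigma_{ess}}
\newcommand{\Se}{\Sigma_{ess}}
\newcommand{\Bl}{\mathcal B(D)}
\newcommand{\X}{\mathcal X}
\newcommand{\Ri}{\mathcal R}

\title{Characterization of the essential spectrum of the Neumann-Poincar\'e
operator in Lipschitz domains via blow-ups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The essential spectrum of the Neumann-Poincar\'e (NP) operator in the energy space
describes the contrasts for which a plasmonic transmission problem is not Fredholm.
For a 2D curvilinear polygon, Perfekt and Putinar showed that it is an interval
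determined by the angles, and Bonnetier and Zhang recovered this interval from
corner singularity functions. We characterize the essential spectrum for every
bounded Lipschitz domain, in every dimension: it is the union of the spectra of the
blow-up limits of the domain. In variational form, the result also holds for
inclusions with spiral points, cusps or snowflake boundaries. We deduce an explicit
formula for 2D domains with infinitely many, oscillating or twisted corners, a
reduction to tangent cones for $C^1$ curvilinear polyhedra, and a necessary and
sufficient condition for compactness. We also construct a 2D Lipschitz domain,
smooth except at one point, whose essential spectrum is a Cantor set.
\end{abstract}

\section{Introduction}

At optical frequencies a metallic particle may have negative permittivity, and it
can then concentrate an electric field near its surface. In the quasi-static regime,
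a particle $D\subset\R^d$ is modeled by the operator $-\mathrm{div}(a\nabla\cdot)$,
where $a=k$ in $D$ and $a=1$ outside. When $k<0$ this operator is not coercive. It is
Fredholm exactly when the contrast $\lambda=\frac{k+1}{2(k-1)}$ avoids the essential
spectrum of the Neumann-Poincar\'e operator $\Ks$, acting on the energy space
$H^{-1/2}(\partial D)$.
\medskip

For a smooth inclusion, $\se(\Ks)=\{0\}$. For a planar domain bounded by finitely
many $C^2$ arcs that meet at angles $\alpha_j$, Perfekt and Putinar~\cite{PP} proved
that
\begin{equation}\label{polygon}
\se(\Ks)=[-\lambda_+,\lambda_+],\qquad
\lambda_+=\max_j\frac12\Big|1-\frac{\alpha_j}{\pi}\Big|.
\end{equation}
Bonnetier and Zhang~\cite{BZ} gave a variational proof for a domain with one straight
corner. They build singular Weyl sequences by truncating the singularity functions
$r^{i\xi}\varphi(\theta)$ studied in~\cite{BCC}.
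\medskip

Perfekt~\cite{P21} later showed that a piecewise $C^3$ corner produces absolutely
continuous spectrum and no singular continuous spectrum. In 3D, the essential spectrum
has been described for rotationally symmetric conical points~\cite{HP}, for
wedges~\cite{P19}, and for Lipschitz polyhedra with flat faces~\cite{LP}. In the last
case, de Le\'on-Contreras and Perfekt identify it with the union of the spectra of the
tangent cones. Ruiz~\cite{Ruiz} has treated self-similar chains of smooth inclusions.
The theory in $L^2(\partial D)$ is quite different, see~\cite{CHPV} for locally
dilation invariant boundaries and~\cite{CoS} for a counterexample to the spectral
radius conjecture. All the above descriptions of the essential spectrum rest on a
dilation invariant model of the singularity, which a general Lipschitz domain does
not have.
\medskip

Our purpose is to dispense with such a model. Let $\Bl$ denote the set of
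\emph{blow-ups} of $D$, that is, of limits of the sets $(D-x_n)/r_n$, where $r_n\to0$
and the centers $x_n$ are free to move. Each blow-up $E$ has an NP spectrum
$\Sigma(E)$, defined in Section~2. Our main result (Theorem~\ref{main}) is that, for
every bounded Lipschitz domain $D\subset\R^d$, $d\ge2$,
\begin{equation}\label{formula}
\se(\Ks)=\bigcup_{E\in\Bl}\Sigma(E).
\end{equation}
No closure is needed on the right. The variational form of~(\ref{formula}) only
requires that the rescaled copies of $D$ form a relatively compact family.
\medskip

The sets $\Sigma(E)$ are not explicit in general, but (\ref{formula}) has several
concrete consequences. In 2D, formula~(\ref{polygon}) holds as soon as the unit
tangent of a Lipschitz boundary has one-sided limits, and so for all convex domains.
More generally, suppose that near a point the opening $\alpha$ and the rate of twist
$\tau=d\theta/d\ln r$ vary slowly with $\ln r$. Then this point contributes the
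symmetric interval with endpoint
\[
\limsup_{r\to0}\ \frac12\sqrt{\frac{(1-\alpha/\pi)^2+\tau^2}{1+\tau^2}}
\]
(Theorem~\ref{planar}). The reduction to tangent cones of~\cite{LP} extends to $C^1$
curvilinear polyhedra in any dimension (Theorem~\ref{cones}). The operator $\Ks$ is
compact if and only if all nontrivial blow-ups are half-spaces
(Theorem~\ref{compact}). Finally, the essential spectrum of a Lipschitz domain need not
be an interval, and is not determined by the tangent cones: it can be a Cantor set
for a curve that has a tangent at every point (Theorem~\ref{cantor}).
\medskip

Formula~(\ref{formula}) is modeled on the theory of limit
operators~\cite{RRS,LaS,SW,Hag}, from which we borrow the idea of localizing
approximate eigenfunctions by averaging over cut-offs. The argument that removes the
closure is adapted from Lindner and Seidel~\cite{LiS}. The difficulty specific to our
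problem is that a Weyl sequence may spread over unboundedly many positions and scales,
and that the discontinuous coefficient couples all these scales. We control the
coupling by a Carleson measure estimate.
\medskip

Section~2 introduces the variational operators and the blow-ups. In Section~3 we
compute the singularity functions and the spectrum of a twisted corner. Section~4
shows that blow-ups generate singular Weyl sequences, and Section~5 proves the other
inclusion in~(\ref{formula}). The consequences listed above are derived in Section~6.

\section{The Poincar\'e variational operator and the blow-ups of an inclusion}

In all that follows, $d\ge2$, $D\subset\R^d$ is a nonempty bounded open set, and
$\Omega$ is a smooth bounded domain that contains $\overline D$. The essential spectrum
of an operator $A$ is the set of $\lambda$ for which $A-\lambda$ is not Fredholm. If
$A$ is self-adjoint, this amounts to the existence of a singular Weyl sequence: unit
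vectors $f_n\rightharpoonup0$ such that $(A-\lambda)f_n\to0$.
\medskip

Let $\dot H^1$ be the space of functions on $\R^d$ with gradient in $L^2$, modulo
constants, with norm $\|\nabla u\|_{L^2}$. For a measurable set $E\subset\R^d$, the
Poincar\'e variational operator $T_E$ is defined by
\[
\int_{\R^d}\nabla T_Eu\cdot\nabla\bar v=\int_E\nabla u\cdot\nabla\bar v,
\qquad u,v\in\dot H^1 .
\]
It is self-adjoint, and $0\le T_E\le I$. We set
\[
\Sigma(E)=\{\tfrac12-\beta:\ \beta\in\sigma(T_E),\ 0<\beta<1\},
\]
and we define $\Se(E)$ in the same way from $\se(T_E)$. The values $0$ and $1$ are left
out because they arise from functions supported on one side of the interface.

Replacing $\dot H^1$ by $H^1_0(\Omega)$ gives the operator $T_D^\Omega$ used
in~\cite{BZ}. The transmission operator
$-\mathrm{div}(a\nabla\cdot):H^1_0(\Omega)\to H^{-1}(\Omega)$ is represented by
$I+(k-1)T_D^\Omega$. When $D$ is Lipschitz, with outer normal $\nu$, the NP operator
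\[
\Ks\varphi(x)=\frac1{|S^{d-1}|}\,\mathrm{p.v.}\!\int_{\partial D}
\frac{(x-y)\cdot\nu(x)}{|x-y|^d}\,\varphi(y)\,ds(y)
\]
is bounded on $H^{-1/2}(\partial D)$, and $(-\frac12+\Ks)\varphi$ is the interior
normal derivative of the single layer potential of $\varphi$, see~\cite{McL}. The link
between these operators is essentially known~\cite{KPS,BZ}. We prove it in the form
that we need.

\begin{proposition}\label{link}
(i) We have $\se(T_D^\Omega)=\se(T_D)$. Hence, for $k\ne0,1$, the transmission operator
is Fredholm if and only if $\frac{k+1}{2(k-1)}\notin\Se(D)$.

(ii) If $D$ is Lipschitz, then $\se(\Ks)=\Se(D)$. Moreover, $\Ks$ is a compact
perturbation of an operator similar to a self-adjoint one.
\end{proposition}

\begin{proof}
(i) Let $J$ and $J_\Omega$ denote the map $u\mapsto\nabla u|_D\in L^2(D)^d$, on
$\dot H^1$ and on $H^1_0(\Omega)$ respectively. Then $T_D=J^*J$ and
$T_D^\Omega=J_\Omega^*J_\Omega$. For $F\in L^2(D)^d$, the function $J^*F-J_\Omega^*F$ is
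harmonic in $\Omega$. By interior estimates, $JJ^*-J_\Omega J_\Omega^*$ is compact. For
any bounded $J$, the operators $JJ^*$ and $J^*J$ have the same nonzero essential
spectrum. Finally, $0$ is an eigenvalue of infinite multiplicity of $T_D$ and of
$T_D^\Omega$.

(ii) The trace map $H^1_0(\Omega)\to H^{1/2}(\partial D)$ is onto, with kernel
$H^1_0(D)\oplus H^1_0(\Omega\setminus\overline D)$. On this kernel
$T_D^\Omega=I\oplus0$, so its orthogonal complement $\mathcal H$ is invariant. Let $S$ be
the single layer potential formed with the Dirichlet Green function of $\Omega$, so that
$\int_\Omega\nabla S\varphi\cdot\nabla\bar v=-\langle\varphi,v\rangle$. Since $-S$ is the
adjoint of the trace map, $S$ is an isomorphism from $H^{-1/2}(\partial D)$ onto
$\mathcal H$. The interior normal derivative of $S\varphi$ is
$(-\frac12+\tilde{\mathcal K})\varphi$, where $\tilde{\mathcal K}-\Ks$ is compact because
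the regular part of the Green function is smooth. Green's formula in $D$ gives
$T_D^\Omega S=S(\frac12-\tilde{\mathcal K})$.

It remains to check that $0,1\notin\se(T_D^\Omega|_{\mathcal H})$. Suppose that
$u_n\rightharpoonup0$ in $\mathcal H$ and $T_D^\Omega u_n\to0$. Then $u_n\to0$ in
$H^1(D)$, by Rellich's theorem. The traces of $u_n$ thus tend to $0$, and so does $u_n$
in $\mathcal H$. For the value $1$, use $\Omega\setminus\overline D$ instead of $D$.
\end{proof}

We identify a pair $g=(x,r)\in\R^d\times(0,\infty)$ with the map $y\mapsto x+ry$. These
maps form a group. We set $E_g=g^{-1}(E)=(E-x)/r$, so that $(E_g)_{g'}=E_{gg'}$. Sets
are taken modulo null sets, and $E_n\to E$ means that $1_{E_n}\to1_E$ in
$L^1_{loc}(\R^d)$. This convergence is metrizable, and $E\mapsto E_g$ is continuous. Let
\[
\X=\overline{\{D_{(x,r)}:x\in\R^d,\ r>0\}},\qquad
\Bl=\bigcap_{\e>0}\overline{\{D_{(x,r)}:x\in\R^d,\ r<\e\}} .
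\]
Both sets are closed and invariant under $E\mapsto E_g$. The elements of $\Bl$ are the
blow-ups of $D$. We call $\emptyset$ and $\R^d$ the trivial blow-ups; for them
$\Sigma(E)$ is empty. We say that $D$ is \emph{tame} if $\X$ is compact.

\begin{lemma}\label{tame}
Assume that there are $C>0$ and $s<d$ such that, for all $x$, $r>0$ and $0<\delta<1$,
the set $\partial D\cap B(x,r)$ can be covered by $C\delta^{-s}$ balls of radius
$\delta r$. Then $D$ is tame.
\end{lemma}

\begin{proof}
Each set $E=D_g$ satisfies the same hypothesis. If $1_E(y+z)\ne1_E(y)$, then $y$ lies
within $|z|$ of $\partial E$. Thus
$\int_{B(0,R)}|1_E(y+z)-1_E(y)|\,dy\le C_R|z|^{d-s}$ for $|z|<1$, uniformly in $g$, and
the Kolmogorov-Riesz theorem applies.
\end{proof}

The hypothesis holds with $s=d-1$ when $\partial D$ is a finite union of bi-Lipschitz
images of subsets of $\R^{d-1}$. In particular, Lipschitz domains are tame. So are
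piecewise smooth planar domains with cusps, and the von Koch snowflake.
\medskip

It is convenient to let $T_E$ act on $L^2=L^2(\R^d)$. Let $\Ri$ be the vector valued
Fourier multiplier with symbol $i\xi/|\xi|$. The relation $\nabla u=\Ri f$ identifies
$\dot H^1$ unitarily with $L^2$, and then $T_E=\Ri^*1_E\Ri$. The unitary operators
$U_gf(y)=r^{-d/2}f((y-x)/r)$ commute with $\Ri$, so that
\begin{equation}\label{cov}
U_g^*T_EU_g=T_{E_g}.
\end{equation}
Moreover, by dominated convergence,
\begin{equation}\label{cont}
E_n\to E\ \text{ and }\ f_n\to f\text{ in }L^2
\quad\Longrightarrow\quad T_{E_n}f_n\to T_Ef\text{ in }L^2 .
\end{equation}

\section{Singularity functions of twisted corners}

In this section $d=2$. For $0<\alpha<2\pi$ and $\tau\in\R$, let
\[
W_{\alpha,\tau}=\{re^{i\theta}:\ r>0,\ |\theta-\tau\ln r|<\alpha/2\},\qquad
\lambda_+(\alpha,\tau)=\frac12\sqrt{\frac{(1-\alpha/\pi)^2+\tau^2}{1+\tau^2}} .
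\]
The set $W_{\alpha,\tau}$ is a sector if $\tau=0$, and is bounded by two logarithmic
spirals otherwise. Its singularity functions have the form
$r^{i\xi}\varphi(\theta-\tau\ln r)$. For $\tau=0$, the dispersion
relation~(\ref{disp}) below is equivalent to that of~\cite{BZ}, and the next result
is in~\cite{PP}.

\begin{proposition}\label{spiral}
We have $\Sigma(W_{\alpha,\tau})=[-\lambda_+(\alpha,\tau),\lambda_+(\alpha,\tau)]$.
\end{proposition}

\begin{proof}
Recall that $C_c^\infty(\R^2\setminus\{0\})$ is dense in $\dot H^1$. In the coordinates
$t=\ln r$ and $\omega=\theta-\tau t\in\R/2\pi\Z$, the Dirichlet integral is
$\iint(|\partial_tu-\tau\partial_\omega u|^2+|\partial_\omega u|^2)\,dt\,d\omega$, and
$W_{\alpha,\tau}=\{|\omega|<\alpha/2\}$. The Fourier transform in $t$ therefore turns
$T_{W_{\alpha,\tau}}$ into a direct integral of operators $T(\xi)$, $\xi\ne0$. Here
$T(\xi)$ is the variational operator of the arc $|\omega|<\alpha/2$ in $H^1(\R/2\pi\Z)$,
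for the energy density
\[
|i\xi\varphi-\tau\varphi'|^2+|\varphi'|^2=(1+\tau^2)\big(|\psi'|^2+s^2|\psi|^2\big),
\qquad s=\frac{\xi}{1+\tau^2},\quad\psi=e^{-i\tau s\omega}\varphi .
\]
The functions that vanish at $\pm\alpha/2$ form a subspace of codimension two, on which
$T(\xi)=I\oplus0$. So the spectrum of $T(\xi)$ consists of eigenvalues.

Let $\beta=\frac12-\lambda\in(0,1)$, and let $a$ equal $k=1-1/\beta$ on the arc and $1$
elsewhere. Then $\beta$ is an eigenvalue if and only if $(a\psi')'=s^2a\psi$ has a
nonzero solution with $\psi(\omega+2\pi)=e^{-2\pi i\tau s}\psi(\omega)$. Across an
interval of length $\ell$ on which $a$ is constant, the vector $(\psi,a\psi'/s)$ is
multiplied by
\[
\begin{pmatrix}\cosh s\ell&a^{-1}\sinh s\ell\\ a\sinh s\ell&\cosh s\ell\end{pmatrix}.
\]
The monodromy matrix has determinant $1$. It thus has the eigenvalue $e^{-2\pi i\tau s}$
if and only if its trace is $2\cos(2\pi\tau s)$, that is,
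\[
2\cosh(\alpha s)\cosh((2\pi-\alpha)s)+(k+k^{-1})\sinh(\alpha s)\sinh((2\pi-\alpha)s)
=2\cos(2\pi\tau s).
\]
Set $\gamma=|1-\alpha/\pi|<1$. Since $k+k^{-1}=2(4\lambda^2+1)/(4\lambda^2-1)$, this
relation reads
\begin{equation}\label{disp}
4\lambda^2=F(s):=\frac{\sinh^2(\gamma\pi s)+\sin^2(\tau\pi s)}
{\sinh^2(\pi s)+\sin^2(\tau\pi s)} .
\end{equation}
The function $F\ge0$ is continuous for $s\ne0$. It tends to $0$ at infinity, and to
$4\lambda_+(\alpha,\tau)^2$ as $s\to0$. From $|\sinh\gamma x|\le\gamma|\sinh x|$ and
$|\sin\tau x|\le|\tau\sinh x|$ we get
\[
1-F(s)\ \ge\ \frac{1-\gamma^2}{1+\tau^2}\ =\ 1-4\lambda_+(\alpha,\tau)^2\ >\ 0 .
\]
The spectrum of the direct integral consists of $0$, $1$ and the closures of the ranges
of the continuous functions $\frac12\pm\frac12\sqrt F$, which gives the result.
\end{proof}

\section{Singular Weyl sequences generated by blow-ups}

We now prove one inclusion in~(\ref{formula}). It holds without any assumption of
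tameness.

\begin{proposition}\label{weyl}
Let $E$ be measurable, and assume that $E_{g_n}\to E'$, where $g_n=(x_n,r_n)$. Then
$\Sigma(E')\subset\Sigma(E)$. If $r_n\to0$, then $\Sigma(E')\subset\Se(E)$.
\end{proposition}

\begin{proof}
Let $\beta\in\sigma(T_{E'})$, and choose unit vectors $f_m$ with
$\|(T_{E'}-\beta)f_m\|<1/m$. By (\ref{cov}) and (\ref{cont}), for fixed $m$ and all
large $n$,
\[
\|(T_E-\beta)U_{g_n}f_m\|=\|(T_{E_{g_n}}-\beta)f_m\|<1/m .
\]
Hence $\beta\in\sigma(T_E)$. For test functions $f,h$ we have
$|\langle U_{g_n}f,h\rangle|\le r_n^{d/2}\|f\|_{L^1}\|h\|_{L^\infty}$. So if $r_n\to0$,
then $U_{g_n}f_m\rightharpoonup0$ for each $m$. As $L^2$ is separable, a diagonal
sequence $U_{g_{n(m)}}f_m$ is a singular Weyl sequence.
\end{proof}

\section{Characterization of the essential spectrum by blow-ups}

In this section $D$ is tame. We fix $\beta\in(0,1)$ and write $A_E=T_E-\beta$, so that
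$\|A_E\|\le1$. The three subsections below establish

\begin{proposition}\label{converse}
If $\beta\in\se(T_D)$, then $\beta\in\sigma(T_E)$ for some $E\in\Bl$.
\end{proposition}

Together with Propositions~\ref{link} and~\ref{weyl} and Lemma~\ref{tame}, this yields
our main result.

\begin{theorem}\label{main}
Let $d\ge2$. Every tame bounded open set $D\subset\R^d$ satisfies
\[
\Se(D)=\bigcup_{E\in\Bl}\Sigma(E).
\]
In particular, for every bounded Lipschitz domain, this union is the essential spectrum
of $\Ks$ on $H^{-1/2}(\partial D)$.
\end{theorem}

\subsection{Controlling the interaction of distant scales}

Let $\phi:\R^d\to[0,1]$ be smooth and radial, equal to $1$ for $|\xi|\le1$ and to $0$ for
$|\xi|\ge2$. For $j\in\Z$, let $P_j$ be the Fourier multiplier with symbol
$\phi(2^{-j}\xi)$, and let $Q_j=P_j-P_{j-1}$. The symbol of $Q_j$ is nonnegative and
supported in $2^{j-1}\le|\xi|\le2^{j+1}$, and these symbols sum to $1$ for $\xi\neq0$.
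Hence $\sum_j\|Q_jf\|^2\le\|f\|^2$.

We use Carleson's inequality \cite[Chapter II, \S2]{Stein} in the following form. For
any measurable functions $m_j\ge0$ and any $f\in L^2$,
\begin{equation}\label{carleson}
\sum_{j\in\Z}\int m_j|P_jf|^2\ \le\ C\,\|f\|^2
\sup_{x\in\R^d,\ n\in\Z}\ 2^{nd}\sum_{j\ge n}\int_{B(x,2^{-n})}m_j ,
\end{equation}
where $C$ depends only on $d$ and $\phi$. For $N\ge3$ we define
\[
T_E^N=\sum_{|j-l|<N}Q_l\,T_E\,Q_j ,
\]
at first on functions whose Fourier transform has compact support in
$\R^d\setminus\{0\}$. The next lemma is the classical paraproduct estimate, combined with
the observation that tameness makes the Carleson norm small.

\begin{lemma}\label{band}
The operators $T_E^N$ extend boundedly to $L^2$, and
\[
\lim_{N\to\infty}\ \sup_{E\in\X}\|T_E-T_E^N\|=0 .
\]
\end{lemma}

\begin{proof}
Let $\hat f$ and $\hat h$ have compact support in $\R^d\setminus\{0\}$, so that the sums
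below are finite. We have
\begin{equation}\label{para}
\langle(T_E-T_E^N)f,h\rangle
=\sum_j\langle T_EP_jf,Q_{j+N}h\rangle+\sum_j\langle T_EQ_{j+N}f,P_jh\rangle .
\end{equation}
By symmetry it suffices to bound the first sum. Its $j$-th term is $\int1_Ew_j$, where
$w_j=P_j\Ri f\cdot\overline{Q_{j+N}\Ri h}\in L^1$. Since $N\ge3$, the function
$\hat w_j$ is supported in $2^{j+N-2}\le|\xi|\le2^{j+N+2}$.

Let $\tilde Q_l=P_{l+2}-P_{l-3}$. This is a convolution with an even Schwartz function,
and its symbol equals $1$ for $2^{l-2}\le|\xi|\le2^{l+2}$. Therefore
$\int1_Ew_j=\int(\tilde Q_{j+N}1_E)\,w_j$. By the Cauchy-Schwarz inequality and
(\ref{carleson}), the first sum in (\ref{para}) is bounded in modulus by
\[
\Big(\sum_j\int|\tilde Q_{j+N}1_E|^2\,|P_j\Ri f|^2\Big)^{1/2}\|h\|
\ \le\ C\,\omega_N^{1/2}\,\|f\|\,\|h\|,
\]
where
\[
\omega_N=\sup_{E'\in\X}\ \sum_{l\ge N}\int_{B(0,1)}|\tilde Q_l1_{E'}|^2 .
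\]
Indeed, the change of variables $g=(x,2^{-n})$ turns the quantity under the supremum in
(\ref{carleson}) into the last sum, with $E'=E_g\in\X$.

To see that $\omega_N\to0$, write $1_{E'}=b+b'$ with $b=1_{E'\cap B(0,2)}$. The decay of
the kernel of $\tilde Q_l$ gives $|\tilde Q_lb'|\le C2^{-l}$ on $B(0,1)$. Plancherel's
theorem gives
\[
\sum_{l\ge N}\|\tilde Q_lb\|^2\le C\int_{|\xi|\ge2^{N-3}}|\hat b|^2 .
\]
Since $D$ is tame, the functions $b$ form a compact subset of $L^2$. So the last
integral tends to $0$ uniformly in $E'\in\X$.
\end{proof}

\subsection{Controlling the spread of approximate eigenfunctions}

We show that an approximate eigenfunction can be replaced, after rescaling, by one that
lies in a fixed compact set.

\begin{proposition}\label{local}
For each $0<\e<1$ there are an integer $L$ and a compact subset $\mathcal C_\e$ of the
unit sphere of $L^2$ with the following property. For every $E\in\X$ and every unit
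vector $f\in L^2$, there exist $g=(x,r)$ and $h\in\mathcal C_\e$ such that
\[
\|A_{E_g}h\|<\|A_Ef\|+\e .
\]
If $\hat f$ vanishes for $|\xi|<\Lambda$, then one can take $r\le2^L/\Lambda$.
\end{proposition}

\begin{proof}
Let $\delta=\e/6$. By Lemma~\ref{band}, we can fix $N$ such that $A_E^N:=T_E^N-\beta$
satisfies $\|A_E^N-A_E\|\le\delta$ for all $E\in\X$. In particular $\|A_E^N\|\le2$. Note
that (\ref{cov}) also holds for $T_E^N$ when $r$ is an integer power of $2$. We fix an
integer $L\ge64N/\delta^2$.
\medskip

\emph{Step 1: localization in scale.} Let $\Pi_j$ be the orthogonal projection onto the
frequencies $2^j\le|\xi|<2^{j+1}$, and let $Z_m=\Pi_m+\dots+\Pi_{m+L-1}$. Then
$\sum_{m\in\Z}\|Z_mv\|^2=L\|v\|^2$ for all $v\in L^2$.

We have $\Pi_lA_E^N\Pi_j=0$ for $|j-l|>N$. Hence $[A_E^N,Z_m]\Pi_j=0$ unless $j-m$ belongs
to $[-N,N)\cup[L-N,L+N)$. For a given $j$, this happens for at most $4N$ values of $m$.
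Since $\|[A_E^N,Z_m]\|\le4$, we obtain $\sum_m\|[A_E^N,Z_m]f\|^2\le64N\le\delta^2L$. By
Minkowski's inequality,
\[
\sum_m\|A_E^NZ_mf\|^2\ \le\ L\big(\|A_E^Nf\|+\delta\big)^2
\ =\ \big(\|A_E^Nf\|+\delta\big)^2\sum_m\|Z_mf\|^2 .
\]
So there is an $m$ with $Z_mf\ne0$ and
$\|A_E^NZ_mf\|\le(\|A_E^Nf\|+\delta)\|Z_mf\|$. Set $r=2^{-m}$, $E'=E_{(0,r)}$ and
$f_1=U_{(0,r)}^*Z_mf/\|Z_mf\|$. Then $\hat f_1$ is supported in $1\le|\xi|\le2^L$, and
\begin{equation}\label{step1}
\|A_{E'}^Nf_1\|\le\|A_E^Nf\|+\delta .
\end{equation}
If $\hat f$ vanishes for $|\xi|<\Lambda$, then $Z_mf\ne0$ forces $2^{m+L}\ge\Lambda$,
which is the stated bound on $r$.
\medskip

\emph{Step 2: localization in space.} Let $\eta$ be a Schwartz function with $\|\eta\|=1$,
whose Fourier transform is supported in $|\xi|\le\kappa\le1/2$. Set
$\eta_y=\eta(\cdot-y)$. The map $v\mapsto\eta_y(x)v(x)$ is an isometry from $L^2(dx)$ to
$L^2(dx\,dy)$. The unitary Fourier transform of $\eta_y(x)v(x)$ in $(x,y)$ is
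$\hat\eta(-\zeta)\hat v(\xi+\zeta)$. Thus, if $\mathcal M$ is a multiplier with a bounded
Lipschitz symbol $\mu$, the Fourier transform of $[\mathcal M,\eta_y]v$ is
$(\mu(\xi)-\mu(\xi+\zeta))\hat\eta(-\zeta)\hat v(\xi+\zeta)$, and
\begin{equation}\label{comm}
\int\|[\mathcal M,\eta_y]v\|^2dy\le\kappa^2\,\mathrm{Lip}(\mu)^2\,\|v\|^2 .
\end{equation}

The Fourier transforms of $f_1$ and $\eta_yf_1$ are supported in
$1/2\le|\xi|\le2^{L+1}$. On such functions, $T_{E'}^N$ acts as the finite sum of the
operators $(\Ri Q_l)^*1_{E'}(\Ri Q_j)$ with $-1\le j\le L+1$ and $|l-j|<N$. The symbols
of the $\Ri Q_j$ are Lipschitz and bounded by $1$, and $1_{E'}$ commutes with $\eta_y$.
Applying (\ref{comm}) to the two outer factors of each term, we find
\[
\Big(\int\|[A_{E'}^N,\eta_y]f_1\|^2dy\Big)^{1/2}\le C(N,L)\,\kappa ,
\]
where the constant does not depend on $E'$, $f_1$ or $\eta$. We now fix $\kappa$ with
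$C(N,L)\kappa\le\delta$, then fix $\eta$, and set $M=\|\,|x|\eta\|$. Since
$\int\|\,|x-y|\eta_yf_1\|^2dy=M^2$, the function
\[
\Theta(y)=\|A_{E'}^N(\eta_yf_1)\|+\frac\delta M\,\|\,|x-y|\eta_yf_1\|
\]
has norm at most $\|A_{E'}^Nf_1\|+2\delta$ in $L^2(dy)$. As $\int\|\eta_yf_1\|^2dy=1$,
there is a point $y$ with $\eta_yf_1\ne0$ and
\begin{equation}\label{step2}
\Theta(y)\le\big(\|A_{E'}^Nf_1\|+2\delta\big)\|\eta_yf_1\| .
\end{equation}

Let $h=U_{(y,1)}^*(\eta_yf_1)/\|\eta_yf_1\|$ and $g=(ry,r)$, so that $E_g=E'_{(y,1)}$. By
(\ref{step1}) and (\ref{step2}), $\|A^N_{E_g}h\|\le\|A^N_Ef\|+3\delta$. Hence
$\|A_{E_g}h\|\le\|A_Ef\|+5\delta$. By (\ref{step2}) again, $h$ belongs to
\[
\mathcal C_\e=\big\{h:\ \|h\|=1,\ \ \|\,|x|h\|\le3M/\delta,\ \
\hat h=0\text{ for }|\xi|>2^{L+1}\big\}.
\]
This set does not depend on $E$ or $f$. It is compact, by Rellich's theorem applied to
$\hat h$.
\end{proof}

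\subsection{Proof of Proposition~\ref{converse}}

For $j\ge1$ and $E\in\X$, let
\[
\mu_j(E)=\min\{\|A_Eh\|:\ h\in\mathcal C_{2^{-j}}\}.
\]
By (\ref{cont}) and the compactness of $\mathcal C_{2^{-j}}$, the function $\mu_j$ is
continuous on $\X$.
\medskip

\emph{Step 1: for each $j$, there is a blow-up $E$ with $\mu_j(E)\le2^{-j}$.}
Let $f_n$ be a singular Weyl sequence for $T_D$ and $\beta$. Let $\Pi$ be the projection
onto the frequencies $|\xi|<\Lambda$. Since $D$ is bounded, the operator
$\Pi T_D=\Ri^*\Pi1_D\Ri$ is Hilbert-Schmidt. Therefore
$\Pi f_n=\beta^{-1}\Pi T_Df_n+o(1)\to0$, for every $\Lambda$. After extracting a
subsequence, removing low frequencies and normalizing, we may assume that
\[
\|f_n\|=1,\qquad A_Df_n\to0,\qquad\hat f_n=0\ \text{ for }|\xi|<n .
\]
Proposition~\ref{local}, with $\e=2^{-j}$, provides $g_n=(x_n,r_n)$ with $r_n\to0$ and
$h_n\in\mathcal C_{2^{-j}}$ such that $\|A_{D_{g_n}}h_n\|\le2^{-j}+o(1)$. A subsequence of
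$D_{g_n}$ converges to some $E\in\Bl$, and $\mu_j(E)\le2^{-j}$ by continuity.
\medskip

\emph{Step 2: one blow-up works for all $j$.} We follow the idea of~\cite{LiS}. Fix $j$.
By Proposition~\ref{local}, the open sets
\[
\{E\in\Bl:\ \mu_j(E_g)<\mu_{j+1}(E)+2^{-j}\}
\]
cover $\Bl$ as $g$ ranges over the group. Since $\Bl$ is compact, it is enough to let $g$
range over a finite set $G_j$.

For each $n$, Step~1 gives $E^{n,n}\in\Bl$ with $\mu_n(E^{n,n})\le2^{-n}$. For
$j=n-1,\dots,1$ in turn, we choose $g\in G_j$ such that $E^{n,j}:=(E^{n,j+1})_g$ satisfies
$\mu_j(E^{n,j})<\mu_{j+1}(E^{n,j+1})+2^{-j}$. By induction,
$\mu_j(E^{n,j})\le2^{1-j}$. Moreover, $E^{n,j}=(E^{n,1})_g$ for some $g$ in the finite set
$G_j'=(G_{j-1}\cdots G_1)^{-1}$, which does not depend on $n$. Thus
\[
\min_{g\in G_j'}\mu_j\big((E^{n,1})_g\big)\le2^{1-j},\qquad n\ge j\ge2 .
\]
Let $E\in\Bl$ be a cluster point of the sequence $E^{n,1}$. By continuity,
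$\min_{g\in G_j'}\mu_j(E_g)\le2^{1-j}$ for all $j\ge2$. In view of (\ref{cov}), this gives
$\inf_{\|f\|=1}\|A_Ef\|=0$, that is, $\beta\in\sigma(T_E)$. \qed

\section{Computation of the essential spectrum}

We use two elementary remarks throughout this section. First, if $D_{(x_n,r_n)}$ converges
to a nontrivial blow-up $E$, then $\mathrm{dist}(x_n,\partial D)=O(r_n)$. After translating
$E$ and extracting a subsequence, we may therefore assume that
\begin{equation}\label{centers}
x_n\in\partial D,\qquad x_n\to p\in\partial D .
\end{equation}
Second, if the maps $\Phi_n$ converge to the identity in $C^1$ on every ball, then
\begin{equation}\label{diffeo}
E_n\to E\quad\Longrightarrow\quad\Phi_n^{-1}(E_n)\to E .
\end{equation}
Indeed, on a given ball $\Phi_n$ is eventually injective, with Jacobian close to $1$. It
then suffices to change variables and to approximate $1_E$ by continuous functions.

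\subsection{Planar domains with slowly varying corners}

Let $d=2$. We say that $D$ is \emph{slowly varying} at $p\in\partial D$ if there are
$t_0\in\R$ and Lipschitz functions $\theta_-,\theta_+,\tau$ on $(-\infty,t_0)$ such that
\begin{itemize}
\item $D\cap B(p,e^{t_0})=\{p+e^{t+i\theta}:\ t<t_0,\ \theta_-(t)<\theta<\theta_+(t)\}$,
\item $\tau$ is bounded, and $\alpha=\theta_+-\theta_-$ stays in a compact subset of
$(0,2\pi)$,
\item $\theta_\pm'(t)-\tau(t)\to0$ and $\tau'(t)\to0$ as $t\to-\infty$ outside a null set.
\end{itemize}
No uniformity in $p$ is required, and neither $\alpha$ nor $\tau$ needs to have a limit.
Curves with such slowly oscillating whirl points have been studied in weighted $L^p$
spaces in~\cite{Rab,BKR}. We set
\[
\lambda_+(p)=\limsup_{t\to-\infty}\lambda_+(\alpha(t),\tau(t)).
\]

\begin{theorem}\label{planar}
If $D$ is slowly varying at every boundary point, then
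\[
\Se(D)=[-\lambda_+,\lambda_+],\qquad\lambda_+=\max_{p\in\partial D}\lambda_+(p),
\]
and the maximum is attained.
\end{theorem}

\begin{proof}
The maps $r\mapsto re^{i\theta_\pm(\ln r)}$ are bi-Lipschitz, and $\partial D$ is compact.
So $D$ is tame by Lemma~\ref{tame}. Let $E$ be a nontrivial blow-up, with centers as in
(\ref{centers}) and $p=0$. We extract subsequences freely, and distinguish two cases.

Suppose that $|x_n|/r_n$ is bounded. After translating $E$, we may take $x_n=0$. Let
$t_n=\ln r_n$. We may assume that $(\alpha(t_n),\tau(t_n))\to(\alpha_*,\tau_*)$ and that
$e^{i\theta_-(t_n)}$ converges. The hypotheses give
$\theta_\pm(t_n+t)-\theta_\pm(t_n)\to\tau_*t$, locally uniformly in $t$. So $E$ is a
rotation of $W_{\alpha_*,\tau_*}$. Conversely, every cluster point $(\alpha_*,\tau_*)$ of
$(\alpha,\tau)$ at $-\infty$ gives a blow-up in this way.

Suppose that $\e_n=r_n/|x_n|\to0$. The points $x_n$ lie on one of the two edges, say
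$x_n=e^{t_n+i\theta_+(t_n)}$. We may assume that $\tau(t_n)\to\tau_*$ and that $x_n/|x_n|$
converges. Let $E_n$ be the set $D_{(x_n,r_n)}$ rotated by the angle $-\theta_+(t_n)$, and
let $\Phi_n(z)=(e^{\e_nz}-1)/\e_n$. Since $\alpha$ stays away from $0$ and $2\pi$, the set
$\Phi_n^{-1}(E_n)$ eventually coincides on any given ball with
\[
\{y_1+iy_2:\ \e_ny_2<\theta_+(t_n+\e_ny_1)-\theta_+(t_n)\}.
\]
These sets converge to $\{y_2<\tau_*y_1\}$. By (\ref{diffeo}), $E$ is a half-plane, that
is, a rotation of $W_{\pi,0}$.

Theorem~\ref{main} and Proposition~\ref{spiral} now give
$\Se(D)=\bigcup_p[-\lambda_+(p),\lambda_+(p)]$. It remains to see that the supremum of
$\lambda_+(p)$ is attained. Since $\Se(D)$ is closed in $(-\frac12,\frac12)$, we only need
this supremum to be less than $\frac12$. Given $p$, the last of the three hypotheses shows
that the direction of the tangent oscillates by less than $\pi/4$ in a small neighborhood
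of any boundary point $p'\ne p$ close to $p$. The two edges issued from such a point $p'$
thus start inside opposite sectors of opening $\pi/4$. At $p'$, this forces $\tau_*=0$ and
$|\alpha_*-\pi|\le\pi/4$ for every cluster point, so that $\lambda_+(p')\le1/8$. By
compactness, $\lambda_+(p)>1/8$ for only finitely many $p$, and at each of them
$\lambda_+(p)<\frac12$.
\end{proof}

\begin{corollary}
Let $D\subset\R^2$ be a bounded Lipschitz domain whose unit tangent has essential one-sided
limits at every point, and let $\alpha(p)$ be the interior angle at $p$. Then
\[
\se(\Ks)=[-\lambda_+,\lambda_+],\qquad
\lambda_+=\max_{p\in\partial D}\frac12\Big|1-\frac{\alpha(p)}\pi\Big| .
\]
\end{corollary}

\begin{proof}
Let $z(s)$ parametrize by arc length one of the two arcs issued from $p=0$. Then
$z'(s)\to e^{i\theta_0}$ and $z(s)/s\to e^{i\theta_0}$ as $s\to0$, so $sz'(s)/z(s)\to1$. Hence
$t=\ln|z|$ is a parameter near $p$, $\arg z\to\theta_0$, and $d(\arg z)/dt\to0$. Thus $D$ is
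slowly varying at $p$, with $\tau=0$ and $\alpha(t)\to\alpha(p)\in(0,2\pi)$.
\end{proof}

The corollary covers piecewise $C^1$ domains without cusps. It also covers all bounded convex
domains, whose corners may be dense in the boundary.

\subsection{Curvilinear polyhedra and conical points}

\begin{theorem}\label{cones}
Let $D\subset\R^d$ be a bounded Lipschitz domain. Assume that for each $p\in\partial D$ there
are an open cone $C_p$ with vertex $0$ and a $C^1$ diffeomorphism $\Phi$, defined on a
neighborhood $V$ of $0$, such that $\Phi(0)=p$, $\Phi'(0)=I$ and
$\Phi(C_p\cap V)=D\cap\Phi(V)$. Then
\[
\se(\Ks)=\bigcup_{p\in\partial D}\Sigma(C_p).
\]
\end{theorem}

\begin{proof}
Let $E$ be a limit of $D_{(x_n,r_n)}$, with $r_n\to0$ and centers as in (\ref{centers}). Set
$y_n=\Phi^{-1}(x_n)$. The maps $\Phi_n(y)=(\Phi(y_n+r_ny)-x_n)/r_n$ converge to the identity in
$C^1$ on every ball. By (\ref{diffeo}), $(C_p)_{(y_n,r_n)}\to E$, and
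Proposition~\ref{weyl} gives $\Sigma(E)\subset\Sigma(C_p)$. The choice $x_n=p$ shows that
$C_p\in\Bl$. We conclude with Theorem~\ref{main}.
\end{proof}

\subsection{Compactness of the NP operator}

Compactness of $\Ks$ on $L^2(\partial D)$ is known when the normal has vanishing mean
oscillation~\cite{HMT}. In the energy space we obtain a necessary and sufficient condition.
For $d=2$, it corresponds to the known characterization of compact Grunsky operators by
asymptotic conformality, see~\cite{Shen}.

\begin{theorem}\label{compact}
Let $D\subset\R^d$ be a bounded Lipschitz domain. Then $\Ks$ is compact on
$H^{-1/2}(\partial D)$ if and only if every nontrivial blow-up of $D$ is a half-space.
\end{theorem}

\begin{proof}
Let $E$ be a half-space. Functions that are odd with respect to $\partial E$ belong to
$\ker T_E\oplus\ker(I-T_E)$. The orthogonal complement of this sum thus consists of even
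functions, and $T_E=\frac12I$ on it. So $\Sigma(E)\subset\{0\}$. If all nontrivial blow-ups are
half-spaces, then $\se(\Ks)\subset\{0\}$ by Theorem~\ref{main}, and $\Ks$ is compact by
Proposition~\ref{link}(ii).

Conversely, assume that $\Ks$ is compact, and let $E$ be a blow-up with centers as in
(\ref{centers}). In suitable coordinates, $D=\{x_d>H(x')\}$ near $p$. Along a subsequence, the
functions $H_n(x')=(H(x_n'+r_nx')-H(x_n'))/r_n$ converge locally uniformly to a Lipschitz
function $H_*$, and $\nabla H_n\to\nabla H_*$ weakly-$*$ in $L^\infty$. Then
$E=\{x_d>H_*(x')\}$.

Take $\varphi,\psi\in C_c^\infty(\R^{d-1})$ real, with disjoint supports and $\int\varphi=0$.
Define $\varphi_n$ and $\psi_n$ on $\partial D$ near $p$ by
\[
\varphi_n\,ds=r_n^{-d/2}\varphi\Big(\frac{x'-x_n'}{r_n}\Big)dx',\qquad
\psi_n=r_n^{1-d/2}\psi\Big(\frac{x'-x_n'}{r_n}\Big),
\]
and by $0$ elsewhere. These scalings preserve the homogeneous $H^{-1/2}$ and $H^{1/2}$ norms on
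$\R^{d-1}$. So $\varphi_n$ is bounded in $H^{-1/2}(\partial D)$, and $\psi_n$ in
$H^{1/2}(\partial D)$. The pairing of $\varphi_n$ with a Lipschitz function is $O(r_n^{d/2})$,
hence $\varphi_n\rightharpoonup0$. Compactness gives $\langle\Ks\varphi_n,\psi_n\rangle\to0$.
We rescale this integral and pass to the limit, which is legitimate since the supports are
disjoint and the integrand is affine in $\nabla H_n$. We get
$\iint K(x',y')\psi(x')\varphi(y')\,dx'dy'=0$, where
\[
K(x',y')=\frac{H_*(y')-H_*(x')-\nabla H_*(x')\cdot(y'-x')}
{\big(|x'-y'|^2+|H_*(x')-H_*(y')|^2\big)^{d/2}} .
\]
As $\varphi$ is arbitrary with mean zero, the function $y'\mapsto\int K(x',y')\psi(x')\,dx'$ is
constant outside the support of $\psi$. It tends to $0$ at infinity, so it vanishes there.
Therefore $K=0$ almost everywhere, and $H_*$ is affine.
\end{proof}

\subsection{Essential spectra with gaps}

\begin{theorem}\label{cantor}
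Let $\mathcal Q\subset[0,1)$ be compact and nonempty. There is a bounded, simply connected
Lipschitz domain $D\subset\R^2$, whose boundary is $C^\infty$ except at one point and has a
tangent at that point, such that
\[
\se(\Ks)=\{0\}\cup\{\pm\tfrac12q^n:\ q\in\mathcal Q,\ n\ge1\}.
\]
In particular, $\se(\Ks)$ is a Cantor set when $\mathcal Q$ is one.
\end{theorem}

We insert rescaled graphs near a point of a flat boundary, a device also used
in~\cite{CWS,CoS}. Our graphs are inverted ellipses, whose spectra are explicit.

\begin{proof}
\emph{Step 1: the profiles.} Let $0\le q<1$. It is classical~\cite{KPS} that an ellipse with
axis ratio $(1-q)/(1+q)$ has the spectrum
\[
\Sigma_q=\{0\}\cup\{\pm\tfrac12q^n:\ n\ge1\}.
\]
To recall why, parametrize its exterior by $z=w+q/w$, $|w|>1$. The real and imaginary parts of
$w^n+q^nw^{-n}$ are harmonic polynomials in $z$. Continued outside the ellipse as bounded
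harmonic functions, they have interior energy $\pi n(1-q^{2n})$ and exterior energy
$\pi n(1\pm q^n)^2$. They are orthogonal for both energies, and their traces are complete modulo
constants. This gives the eigenvalues $\beta=\frac12(1\mp q^n)$.

Let $c=(1-q)^2/(1+q)^2$. The inversion $z\mapsto1/\bar z$ preserves Dirichlet integrals, and maps
the ellipse $\{x^2+cy^2<y\}$ onto
\[
E_q=\{G>0\},\qquad G(x,y)=y^2(y-c)+x^2(y-1).
\]
Hence $\Sigma(E_q)=\Sigma_q$. We have $G\le0$ for $y\le c$, $G(x,1)\ge0$, and
$\partial_yG\ge c^2+x^2$ for $y\ge c$. Consequently $E_q=\{y>1+b_q(x)\}$, where
$c-1\le b_q\le0$ and $b_q(x)$ is smooth in $(q,x)$. The equation $G=0$ gives
$|b_q(x)|\le x^{-2}$ and $b_q'=-2xb_q/\partial_yG$. So, uniformly in $q\in\mathcal Q$,
\[
|b_q(x)|+|b_q'(x)|\le C(1+|x|)^{-2}.
\]

\emph{Step 2: the domain.} Choose a sequence $q_j\in\mathcal Q$ whose set of cluster points is
$\mathcal Q$. Let $\chi\in C_c^\infty(-1,1)$ satisfy $0\le\chi\le1$ and $\chi=1$ near $0$, and set
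\[
H(x)=\sum_{j\ge1}\chi\big(2^{j+2}(x-2^{-j})\big)\,4^{-j}\,b_{q_j}\big(4^j(x-2^{-j})\big).
\]
The terms are supported in the disjoint intervals $I_j=[\frac34\,2^{-j},\frac54\,2^{-j}]$. On $I_j$,
\begin{equation}\label{bumps}
|H(x)|\le4^{-j}\le2x^2,\qquad|H'(x)|\le C\big(1+4^j|x-2^{-j}|\big)^{-2}.
\end{equation}
Thus $H$ is Lipschitz, smooth away from $0$, and $H'(0)=0$. Let $D$ be a Jordan domain that
coincides with $\{y>H(x)\}$ near the origin and is smooth elsewhere.
\medskip

\emph{Step 3: the blow-ups.} The centers $(2^{-j},0)$ and the scales $4^{-j}$ produce, along
subsequences, a translate of each $E_q$, $q\in\mathcal Q$. We claim that every nontrivial blow-up
$E$ is a half-plane or a rescaled copy of one of these sets. The formula then follows from
Theorem~\ref{main}.

Take centers as in (\ref{centers}). If $p\ne0$, then $E$ is a half-plane. Otherwise the centers
are $(a_n,H(a_n))$ with $a_n\to0$, and $E=\{y>H_*(x)\}$, where $H_*$ is a locally uniform limit of
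$H_n(x)=(H(a_n+r_nx)-H(a_n))/r_n$. We may assume that $H_*\not\equiv0$. Then there are
$R,\delta>0$ such that, for large $n$, the oscillation of $H$ on $J_n=[a_n-Rr_n,a_n+Rr_n]$ is at
least $\delta r_n$.

Since $|H(x)|\le2x^2$, this forces $|a_n|/r_n\to\infty$. So for large $n$, the interval $J_n$ meets
exactly one $I_j$, with $j=j(n)\to\infty$. The first bound in (\ref{bumps}) gives
$r_n\le C4^{-j}$. As $\sup_{J_n}|H'|\ge\delta/(2R)$, the second bound then gives
$|a_n-2^{-j}|\le C4^{-j}$. Along a subsequence,
\[
q_j\to q\in\mathcal Q,\qquad4^j(a_n-2^{-j})\to s,\qquad4^jr_n\to\rho\ge0 .
\]
For $x$ in a bounded set, the cut-off equals $1$ near $a_n+r_nx$ when $n$ is large. Hence
$H_n'(x)\to b_q'(s+\rho x)$ locally uniformly. If $\rho=0$, then $E$ is a half-plane. If $\rho>0$,
it is a rescaled copy of $E_q$. This proves the claim.

Finally, if $\mathcal Q$ is a Cantor set, the compact set $\se(\Ks)$ has no isolated point, and it
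has empty interior by Baire's theorem.
\end{proof}

One may add a straight corner of angle $\alpha\ne\pi$ elsewhere on this boundary. By
Theorem~\ref{main}, this adds the interval $[-\lambda_+,\lambda_+]$, where
$\lambda_+=\frac12|1-\alpha/\pi|$. Given any nonempty compact set
$Y\subset[\lambda_+,\sqrt{\lambda_+/2}\,]$, the choice $\mathcal Q=2Y$ then yields a Lipschitz
domain with a single corner for which
\[
\se(\Ks)=(-Y)\cup[-\lambda_+,\lambda_+]\cup Y .
\]
So (\ref{polygon}) can fail if one only assumes that the boundary has two half-tangents at each
point.

\begin{thebibliography}{99}

\bibitem{BCC} A.-S. Bonnet-Ben Dhia, L. Chesnel and X. Claeys, Radiation condition for a
non-smooth interface between a dielectric and a metamaterial,
\emph{Math. Models Methods Appl. Sci.} 23 (2013).

\bibitem{BZ} E. Bonnetier and H. Zhang, Characterization of the essential spectrum of the
Neumann-Poincar\'e operator in 2D domains with corner via Weyl sequences,
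\emph{Rev. Mat. Iberoam.} 35 (2019), 925--948.

\bibitem{BKR} A. B\"ottcher, Yu. I. Karlovich and V. S. Rabinovich, The method of limit operators
for one-dimensional singular integrals with slowly oscillating data,
\emph{J. Operator Theory} 43 (2000), 171--198.

\bibitem{CHPV} S. N. Chandler-Wilde, R. Hagger, K.-M. Perfekt and J. A. Virtanen, On the spectrum
of the double-layer operator on locally-dilation-invariant Lipschitz domains, arXiv:2301.12208.

\bibitem{CWS} S. N. Chandler-Wilde and E. A. Spence, Coercivity, essential norms, and the Galerkin
method for second-kind integral equations on polyhedral and Lipschitz domains,
\emph{Numer. Math.} 150 (2022).

\bibitem{CoS} M. J. Colbrook and S. Sadeghi, A counterexample to Kenig's conjecture for the
Laplace double-layer operator, arXiv:2609.07947.

\bibitem{Hag} R. Hagger, Limit operators, compactness and essential spectra on bounded symmetric
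domains, arXiv:1801.08442.

\bibitem{HP} J. Helsing and K.-M. Perfekt, The spectra of harmonic layer potential operators on
domains with rotationally symmetric conical points, \emph{J. Math. Pures Appl.} 118 (2018).

\bibitem{HMT} S. Hofmann, M. Mitrea and M. Taylor, Singular integrals and elliptic boundary
problems on regular Semmes-Kenig-Toro domains, \emph{Int. Math. Res. Not.} (2010).

\bibitem{KPS} D. Khavinson, M. Putinar and H. S. Shapiro, Poincar\'e's variational problem in
potential theory, \emph{Arch. Ration. Mech. Anal.} 185 (2007).

\bibitem{LaS} Y. Last and B. Simon, The essential spectrum of Schr\"odinger, Jacobi, and CMV
operators, \emph{J. Anal. Math.} 98 (2006).

\bibitem{LP} M. de Le\'on-Contreras and K.-M. Perfekt, The quasi-static plasmonic problem for
polyhedra, arXiv:2103.13071.

\bibitem{LiS} M. Lindner and M. Seidel, An affirmative answer to a core issue on limit operators,
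\emph{J. Funct. Anal.} 267 (2014).

\bibitem{McL} W. McLean, \emph{Strongly Elliptic Systems and Boundary Integral Equations},
Cambridge University Press, 2000.

\bibitem{P19} K.-M. Perfekt, The transmission problem on a three-dimensional wedge,
\emph{Arch. Ration. Mech. Anal.} 231 (2019).

\bibitem{P21} K.-M. Perfekt, Plasmonic eigenvalue problem for corners: limiting absorption
principle and absolute continuity in the essential spectrum,
\emph{J. Math. Pures Appl.} 145 (2021).

\bibitem{PP} K.-M. Perfekt and M. Putinar, The essential spectrum of the Neumann-Poincar\'e
operator on a domain with corners, \emph{Arch. Ration. Mech. Anal.} 223 (2017).

\bibitem{Rab} V. Rabinovich, Potential type operators on curves with vorticity points,
\emph{Z. Anal. Anwendungen} 18 (1999), 1065--1081.

\bibitem{RRS} V. Rabinovich, S. Roch and B. Silbermann, \emph{Limit Operators and Their
Applications in Operator Theory}, Birkh\"auser, 2004.

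\bibitem{Ruiz} M. Ruiz, A block-Toeplitz approach to the spectrum of the Neumann-Poincar\'e
operator on self-similar chains, arXiv:2608.30991.

\bibitem{Shen} Y. Shen, On Grunsky operator, \emph{Sci. China Ser. A} 50 (2007).

\bibitem{SW} J. \v Spakula and R. Willett, A metric approach to limit operators, arXiv:1408.0678.

\bibitem{Stein} E. M. Stein, \emph{Harmonic Analysis: Real-Variable Methods, Orthogonality, and
Oscillatory Integrals}, Princeton University Press, 1993.

\end{thebibliography}
\end{document}
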